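# Large values on the quartic moment curve and the bound $\zeta(\frac12+it)\ll t^{3/20+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\zeta(\frac12+it)\ll_\varepsilon(1+|t|)^{3/20+\varepsilon}$, improving Bourgain's exponent $13/84$. More generally, $(\frac3{20}+\varepsilon,\frac{13}{20}+\varepsilon)$ is an exponent pair. The main new ingredient is a large value estimate for the sums in the first spacing problem of the Bombieri–Iwaniec method. Their critical moment is the twelfth, but on well-spread sets of points they obey the bound that a twentieth moment would give.

## 1. Introduction

The Lindelöf hypothesis asserts that $\zeta(\frac12+it)\ll(1+|t|)^{\vartheta+\varepsilon}$ with $\vartheta=0$. The classical exponent is $\vartheta=1/6$. Bombieri and Iwaniec [BI] obtained $9/56=0.1607\ldots$. Work of Huxley, Watt and Kolesnik on their method led to Huxley's $32/205=0.1560\ldots$ [Hu2]. The best exponent previously known is Bourgain's $13/84=0.1547\ldots$ [B], which comes from a sharp $L^{12}$ estimate for a curve in $\mathbb R^4$.

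That estimate motivated much of the theory of small cap decoupling [DGW, GM]. Recently Glidewell [Gl] proved a continuum of such estimates in $\mathbb R^4$, and Jeong and Oh [JO] proved the Demeter–Guth–Wang conjecture in all dimensions. New exponent pairs were found in [TTY] and [W]. These results do not lower $13/84$.

**Theorem 1.** For every $\varepsilon>0$, $\ \zeta(\frac12+it)\ll_\varepsilon(1+|t|)^{3/20+\varepsilon}$.

This follows from a new exponent pair. Write $e(x)=e^{2\pi ix}$.

**Theorem 2.** For all $\beta,\varepsilon>0$ there are $P\in\mathbb N$ and $\delta>0$ with the following property. If $F\in C^{P+1}[1,2]$ is real and
$$\|F'(y)-y^{-\beta}\|_{C^P[1,2]}\le\delta,\tag{1.1}$$
then for $1\le M\le T$ and every interval $I\subset[M,2M]$,
$$\sum_{m\in I}e\big(TF(m/M)\big)\ll_{\beta,\varepsilon}M^{1/2}T^{3/20+\varepsilon}.$$

To state the main analytic estimate, let $H$ be a power of two, let $|a_n|\le1$, and put
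$$\Gamma(s)=(s,s^2,s^3,s^4),\qquad s_n=\sqrt{n/H},\qquad f(x)=H^{-1/2}\sum_{H\le n<4H}a_ne(x\cdot\Gamma(s_n)).$$

**Theorem 3.** Let $(\mathbf x_j)$ be a family of at most $Z$ points in the box
$$|x_1|,|x_2|\ll H,\qquad|x_3|,|x_4|\ll H^2.\tag{1.2}$$
Let $B(K)$ be the number of ordered pairs $(i,j)$ with $|\mathbf x_i-\mathbf x_j|_\infty\le K$. Then
$$\sum_j|f(\mathbf x_j)|\ll_\varepsilon H^\varepsilon Z\left(H^{3/28}+\Big(\frac{H^6B(1)}{Z^2}\Big)^{1/20}\right)\left(1+\max_{H^{1/4}\le K\le4H^{1/2}}\frac{H^4B(K)}{K^2Z^2}\right)^{1/7}.$$

Bourgain's twelfth moment gives $H^\varepsilon Z(H^6B(1)/Z^2)^{1/12}$. The last factor in Theorem 3 is bounded when the coordinates $(x_3,x_4)$ of the points are evenly spread at scale $H^{1/4}$.

**Idea of the proof.** Cut the curve into arcs of length $H^{-1/4}$. Where the corresponding pieces of $f$ have their typical size on average, refined decoupling gives a twentieth moment bound. Decoupling for the cone over $\Gamma'$ shows that this average is large on only about $H^{7/2}$ cubes of side $H^{1/4}$. The points of the Bombieri–Iwaniec method are spread over at least that many cubes. For $W$ points with $B(1)\approx W$ one has $T=W^3H^2$, and the resulting bound is $M^{1/2}W^{1/2}(H^6/W)^{1/20}=M^{1/2}T^{3/20}$.

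**Sources.** The starting point was [Gl, §8], where level sets at coarse scales decay faster than the critical moment requires. We use the high–low method [GMW], with the cone geometry and pruning of [GM]. We also use wave envelopes [GWZ]; the boxes in Section 4 occur in [JO] as well. Lemma 5 is a form of refined decoupling [GIOW, CLPY], proved with the iteration of [PS]. Level set bounds for Weyl sums were combined with the double large sieve in [W]. Section 5 follows [BI, HW, Hu1], but we give proofs because we need spacing estimates at several scales.

**Notation.** $A\lessapprox B$ means $A\ll_\varepsilon H^\varepsilon B$ in Sections 2–4, and $A\ll_\varepsilon T^\varepsilon B$ afterwards. We assume that $H$ and $T$ are large. In Sections 2–4, the letters $\sigma,\tau,\rho,\theta$ denote dyadic subintervals of $[1,2)$, the scales $K,L$ are powers of two, and $\operatorname{av}$ is an arithmetic mean.

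## 2. Weighted decoupling

Let $\|\cdot\|$ be a norm on a Euclidean space, with unit ball of volume $v$. The *spectrum* of a function is the support of its Fourier transform. Relative to this norm:

- a positive function $m$ is *tempered* if $m(x+y)\ll(1+\|y\|)^{O(1)}m(x)$;
- a bounded function is *band-limited* if $|\xi\cdot y|\ll\|y\|$ for all $y$ and all $\xi$ in its spectrum;
- a kernel $\eta\ge0$ is *adapted* if $\eta(y)\ll_Av^{-1}(1+\|y\|)^{-A}$ for all $A$.

The norms will vary, but the implied constants will not. The following standard facts hold uniformly, by a linear change of variables. If a modulation of $F$ is band-limited and $q\ge1$, then
$$|F|^q\ll|F|^q*\eta\quad\text{for an adapted }\eta.\tag{2.1}$$
If $m$ is tempered and $\eta$ is adapted, then $m*\eta\ll m$, and convolution with $\eta$ is bounded on $L^q(m)$. There is an adapted probability density $\eta_0$ whose spectrum satisfies $|\xi\cdot y|\le\|y\|/4$ for all $y$.

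**Lemma 4.** Let $m$ be tempered, $|F|\ll m$ and $\lambda>0$. Put $F^\sharp=F\cdot(1_{\{m>\lambda\}}*\eta_0)$ and $F^\flat=F-F^\sharp$. Then $|F^\flat|,|F^\sharp|\le|F|$, and for an adapted $\eta$,
$$|F^\flat|\ll\lambda,\qquad|F^\sharp|\ll(m1_{\{m>\lambda\}})*\eta.$$

*Proof.* Insert $|F(x)|\ll(1+\|y\|)^{O(1)}m(x-y)$ in the convolutions defining $F^\sharp$ and $F^\flat=F\cdot(1_{\{m\le\lambda\}}*\eta_0)$. ∎

The spectra of $F^\flat$ and $F^\sharp$ lie in the sum of the spectra of $F$ and $\eta_0$.

Our one deep input is the decoupling theorem [BD, BDG], in its usual local form (see [D]). Let $r\ge2$ and $p=r(r+1)$. For $1\le i\le D$, let $F_i$ be a bounded function on $\mathbb R^r$ with spectrum within $O(D^{-r})$ of $\{(t,\dots,t^r):(i-1)/D\le t\le i/D\}$. For a cube $Q$ of side $D^r$ and centre $c_Q$, put $w_Q=(1+|x-c_Q|/D^r)^{-E}$. Then
$$\int_Q\Big|\sum_iF_i\Big|^p\ll_{\varepsilon,E}D^\varepsilon\Big(\sum_i\|F_i\|_{L^p(w_Q)}^2\Big)^{p/2}.\tag{2.2}$$

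**Lemma 5.** Let $\gamma:[1,2]\to\mathbb R^{r+1}$ be smooth, with $\det(\gamma,\gamma',\dots,\gamma^{(r)})\ne0$. Put $\|y\|_\tau=\sup_{s\in\tau}|y\cdot\gamma(s)|$, $p=r(r+1)$ and $k=p/2-1$. For each $\tau\subset\sigma$ of length $1/L$, let $F_\tau$ be band-limited and $m_\tau$ tempered for $\|\cdot\|_\tau$. Suppose that $|\xi|\gg1$ on the spectrum of $F_\tau$. Then
$$\int\frac{|\sum_\tau F_\tau|^p}{(\sum_\tau m_\tau)^k}\ll_\varepsilon L^\varepsilon\sum_\tau\int\frac{|F_\tau|^p}{m_\tau^k}.$$

*Proof.* For an interval $\rho$ with left endpoint $s_\rho$, consider the basis $v_j^\rho=|\rho|^j\gamma^{(j)}(s_\rho)/j!$, $0\le j\le r$. Taylor's formula gives $\|y\|_\rho\ll\max_j|y\cdot v_j^\rho|$. Testing on the dual basis shows that each frequency of $F_\tau$ is $\sum_jc_jv_j^\tau$ with $c_j\ll1$. We may assume that $L$ is large, and then $|c_0|\asymp1$.

Fix a large power of two $D$. We make two reductions, each costing a factor $O_D(1)$.

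First, replace $m_\tau(x)$ by $\sup_ym_\tau(x+y)(1+D^{-r}\|y\|_\tau)^{-A}$, where $A$ is its exponent of temperedness. Then
$$m_\tau(x+y)\le(1+D^{-r}\|y\|_\tau)^Am_\tau(x).\tag{2.3}$$
Second, apply a smooth partition of unity in $c_0$. Its multipliers are convolutions with Schwartz functions along a vector of $\|\cdot\|_\tau$-norm $O(1)$, so they are bounded on $L^p(m_\tau^{-k})$. We may therefore assume that $c_0=c+O(D^{-r})$, where $|c|\asymp1$ and $c$ does not depend on $\tau$.

Write $F_\rho$ and $m_\rho$ for the sums over $\tau\subset\rho$. Suppose that $D^r/L\le|\rho|\le D^{-r}$. In the basis $(v_j^\rho)$, the frequencies of $F_\tau$, for $\tau\subset\rho$, are
$$c(1,t,\dots,t^r)+O(D^{-r}),\qquad t=(s_\tau-s_\rho)/|\rho|.$$
In the dual coordinates, $\|y\|_\tau\le\|y\|_\rho\ll|y|$. Divide $\rho$ into $D$ equal intervals $\rho'$. Apply (2.2) with the zeroth coordinate fixed, integrate in that coordinate, and use the inequalities of Minkowski and Hölder. For each cube $Q$ of side $D^r$ this gives
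$$\int_Q|F_\rho|^p\ll_\varepsilon D^\varepsilon m_\rho(c_Q)^k\sum_{\rho'}m_{\rho'}(c_Q)^{-k}\int|F_{\rho'}|^pw_Q.$$
Take $E=Ak+r+2$, use (2.3), and sum over a tiling by such cubes. We obtain
$$\int|F_\rho|^pm_\rho^{-k}\le C_\varepsilon D^\varepsilon\sum_{\rho'}\int|F_{\rho'}|^pm_{\rho'}^{-k},$$
with $C_\varepsilon$ independent of $D$. Choose $D$ with $D^\varepsilon\ge C_\varepsilon$ and iterate. At the beginning and the end, split into at most $D^r$ intervals by the triangle inequality. The total loss is $O_D(L^{2\varepsilon})$. ∎

We work in $\mathbb R^d$ with $d=4$ or $d=3$. When $d=3$, the variables are $x'=(x_2,x_3,x_4)$ and $\Gamma(s)$ means $(s^2,s^3,s^4)$. In both cases $e_2$ is the unit vector in the direction of $x_2$. Put $\mathbb EF=\int Fw$, where $w$ is the probability density proportional to
$$(1+|x'|/H^2)^{-10}\quad(d=3),\qquad(1+|x_1|/H)^{-10}(1+|x'|/H^2)^{-10}\quad(d=4).$$
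Define the norms
$$|y|_{\tau,K}=K^{-1}\sup_{s\in\tau}|y\cdot\Gamma'(s)|,\qquad|y|_\tau=|y|_{\tau,1/|\tau|}.$$
The function $y\cdot\Gamma'(s)$ is a polynomial of degree at most three, divisible by $s$ if $d=3$. So enlarging $\tau$ by a bounded factor gives an equivalent norm, and $|y|\ll K|\tau|^{1-d}|y|_{\tau,K}$. In particular $w$ is tempered for $|\cdot|_{\tau,K}$ if
$$K|\tau|^{1-d}\ll H^{5-d}.\tag{2.4}$$

**Corollary 6.** Divide $\sigma$ into $Q$ equal intervals $\tau$. Assume (2.4), and let $m_\tau$ be tempered for $|\cdot|_{\tau,K}$.

(a) Let $p=d(d-1)$. Suppose that $F_\tau$ is band-limited for $|\cdot|_{\tau,K}$, that $|\xi|\gg1/K$ on its spectrum, and that $|F_\tau|\ll m_\tau$. Then
$$\mathbb E\frac{|\operatorname{av}F_\tau|^p}{(\operatorname{av}m_\tau)^{p/2-1}}\lessapprox Q^{-p/2}\operatorname{av}\mathbb E|F_\tau|^{p/2+1}.$$

(b) Let $p=d(d+1)$ and $K=1/|\tau|$. Suppose that $e(-x\cdot\Gamma(s_\tau))F_\tau$ is band-limited for $|\cdot|_\tau$. Then
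$$\mathbb E\frac{|Q^{-1/2}\sum F_\tau|^p}{(\operatorname{av}m_\tau)^{p/2-1}}\lessapprox\operatorname{av}\mathbb E\frac{|F_\tau|^p}{m_\tau^{p/2-1}}.$$

*Proof.* With $k=p/2-1$, absorb $w$ by replacing $m_\tau$ with $m_\tau w^{-1/k}$. For (a), dilate by $K$ and apply Lemma 5 with $\gamma=\Gamma'$.

For (b), add a variable $x_0$. Apply Lemma 5 with $\gamma=(1,\Gamma)$, the functions $e(x_0)F_\tau$, and the extra factor $(1+|x_0|/K^4)^{2/k}$ in the weights. The hypotheses hold because $|y|_\tau+|y_0|/K^4\ll\sup_\tau|y_0+y\cdot\Gamma|$, by Markov's inequality for polynomials. The integral over $x_0$ cancels. ∎

When $Q=1$, part (a) needs only the hypothesis $|F_\tau|\ll m_\tau$.

## 3. Estimates in three dimensions

For $|\tau|\ge1/(4H)$ put
$$f_\tau(x)=(H|\tau|)^{-1/2}\sum_{s_n\in\tau}a_ne(x\cdot\Gamma(s_n)).$$
In this section $d=3$: we fix $x_1$ and absorb it into the $a_n$. All estimates are uniform in $|a_n|\le1$, and hence also under translations.

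Let $\omega_\tau(y)=|\tau|^6(1+|y|_\tau)^{-10}$, which has integral $\asymp1$. Define
$$G_\tau=1+|f_\tau|^2*\omega_\tau,\qquad G_{\sigma,K}=\operatorname{av}_{\tau\subset\sigma,\,|\tau|=1/K}G_\tau.$$
Then $G_\tau$ is tempered for $|\cdot|_\tau$, with exponent $10$, and $|f_\tau|^2\ll G_\tau$ by (2.1). Moreover
$$G_\tau*\omega_\rho\ll G_\tau\qquad(\tau\subset\rho).\tag{3.1}$$
To see this, we check that $\omega_\tau*\omega_\rho(x)\ll\omega_\tau(x)$. This is clear if $|x|_\tau\le1$, so suppose that $|x|_\tau>1$. If $|y|_\tau\le|x|_\tau/2$, then $\omega_\tau(x-y)\ll\omega_\tau(x)$. For the other $y$, the inequality $|y|_\rho\ge(|\rho|/|\tau|)|y|_\tau$ gives $\omega_\rho(y)\ll\omega_\tau(x)$. Integrating proves the claim.

Fix a smooth $\chi$ equal to $1$ on $[-4,4]$ and supported in $[-8,8]$. Let $\mathcal P_K$ be the Fourier multiplier $\chi(K\xi_2)-\chi(2K\xi_2)$, supported in $2/K\le|\xi_2|\le8/K$. Let $V$ and $Y$ be the least powers of two with
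$$V\ge H^{1/4},\qquad Y\ge H^{2/3}.$$
Let $\mathfrak m(K)$ be the supremum of $\mathbb E|f_\tau|^8$ over $|\tau|=1/K$ and over all coefficients.

**Lemma 7.** There is an absolute $C_0$ such that, for $|\sigma|=1/L$ and $L\le K\le Y$,
$$\mathbb E\,G_{\sigma,K}^41_{\{G_{\sigma,K}>C_0\}}\lessapprox L^3H^{-5/3}+\max_{K\le K'\le Y}(L/K')^3\mathfrak m(K').$$

*Proof.* Put $\mathcal G=\max_{K\le K_1\le4H}G_{\sigma,K_1}$. The constant term of $G_{\sigma,K_1}$ is $O(1)$. Its other frequencies satisfy $1/H\le|\xi_2|\le4/K_1$. Thus
$$G_{\sigma,K_1}=O(1)+\sum_{K_1\le K'\le4H}\mathcal P_{K'}G_{\sigma,K_1}.$$
Since $\mathcal G\ge G_{\sigma,K'}$, for large $C_0$ we get
$$\mathcal G^41_{\{\mathcal G>C_0\}}\lessapprox\sum_{K\le K_1\le K'\le4H}\frac{|\mathcal P_{K'}G_{\sigma,K_1}|^6}{G_{\sigma,K'}^2}.\tag{3.2}$$

Fix $K_1$ and $K'$. For $\tau,\tau'\subset\sigma$ of length $1/K'$, write $\tau'\sim\tau$ if their distance is at most $4/K'$. Let $\tau_1\supset\tau$ have length $1/K_1$. Then
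$$\mathcal P_{K'}G_{\sigma,K_1}=\operatorname{av}_\tau F_\tau,\qquad F_\tau=\sum_{\tau'\sim\tau,\ \tau'\subset\tau_1}\mathcal P_{K'}(f_\tau\overline{f_{\tau'}})*\omega_{\tau_1}.$$
The frequencies of $F_\tau$ are differences $\Gamma(s)-\Gamma(s')$ with $s\in\tau$ and $|s-s'|\asymp1/K'$. So $F_\tau$ is band-limited for $|\cdot|_\tau$. By (3.1),
$$|F_\tau|\ll m_\tau:=\sum_{\tau'\sim\tau}G_{\tau'}.$$
The weight $m_\tau$ is tempered, and $\operatorname{av}m_\tau\ll G_{\sigma,K'}$.

If $K'\le Y$, Corollary 6(a) bounds the expectation of this term of (3.2) by
$$\lessapprox(L/K')^3\operatorname{av}\mathbb E|F_\tau|^4\ll(L/K')^3\mathfrak m(K').$$
The last step uses Minkowski's inequality and uniformity under translations.

If $K'>Y$, let $L'$ be the least power of two with $L'\ge\max(L,H/\sqrt{K'})$. Then $L'\le K'$. For $|\rho|=1/L'$, let $F_\rho$ and $m_\rho$ be the means of $F_\tau$ and $m_\tau$ over $\tau\subset\rho$. Either $L'=L$ or $K'L'^2\ll H^2$. Hence Corollary 6(a), with the norms $|\cdot|_{\rho,K'}$, gives the bound $(L/L')^3\operatorname{av}\mathbb E|F_\rho|^4$.

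Put $X=H/L'$ and $\ell=H/K'\le X$. For fixed $x_3$,
$$F_\rho=X^{-1}\sum_{n,l}c_{n,l}\,e\big(lx_2/H+(2nl-l^2)x_4/H^2\big).$$
Here $c_{n,l}\ll1$, $|l|\asymp\ell$, and $n$ lies in an interval of length $O(X)$. The weight $w$ is comparable to a constant on each period cell in $(x_2,x_4)$. So the fourth moment is at most $O(X^{-4})$ times the number of solutions of
$$l_1+l_2=l_3+l_4,\qquad\sum_{i=1,2}(2n_il_i-l_i^2)=\sum_{i=3,4}(2n_il_i-l_i^2).$$
Given the $l_i$, $n_1$ and $n_2$, there are $O(X\gcd(l_3,l_4)/\ell)$ choices of $(n_3,n_4)$. There are therefore $\lessapprox\ell^2X^3$ solutions. Our bound becomes
$$\Big(\frac L{L'}\Big)^3\frac{\ell^2}X=\frac{L^3H}{(L'K')^2}\le\frac{L^3}{HK'}\le L^3H^{-5/3}.\qquad∎$$

**Proposition 8.** If $|\sigma|=1/L$ and $L\le K\le Y$, then
$$\mathbb E\,G_{\sigma,K}^41_{\{G_{\sigma,K}>C_0\}}\lessapprox(L/K)^3(1+KH^{-1/3}).\tag{3.3}$$
If $|\theta|=1/V$, then
$$\mathbb E\min(|f_\theta|,V^{1/2})^{68/7}\lessapprox1.\tag{3.4}$$

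*Proof.* Let $|\rho|=1/Y$. Trivially $|f_\rho|\ll H^{1/6}$. The classical sixth moment bound for quadratic Weyl sums, applied in $(x_2,x_4)$, gives $\mathbb E|f_\rho|^6\lessapprox1$. Hence $\mathfrak m(Y)\lessapprox H^{1/3}$ and $\mathbb E|f_\rho|^{12}\lessapprox H$.

Let $|\tau|=1/K\ge1/Y$ and $b=G_{\tau,Y}$. We claim that
$$I_1:=\mathbb E|f_\tau|^{12}b^{-3}\lessapprox1,\qquad I_2:=\mathbb Eb^41_{\{b>C_0\}}\lessapprox K^3H^{-5/3},\qquad I_3:=\mathbb E|f_\tau|^{12}\lessapprox H.$$
For $I_1$, apply Corollary 6(b) with $m_\rho=G_\rho^{3/5}$. We have $(\operatorname{av}m_\rho)^5\le b^3$ and $|f_\rho|^{12}m_\rho^{-5}\ll|f_\rho|^6$. The bound for $I_2$ is Lemma 7. For $I_3$, apply Corollary 6(b) with $m_\rho=1$.

On $\{b\le C_0\}$, the bound for $I_1$ controls every moment of $f_\tau$ up to the twelfth. On the complement, Hölder's inequality gives
$$\mathbb E|f_\tau|^81_{\{b>C_0\}}\le I_1^{4/9}I_2^{1/3}I_3^{2/9}\lessapprox KH^{-1/3}.$$
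Thus $\mathfrak m(K)\lessapprox1+KH^{-1/3}$, and Lemma 7 gives (3.3).

For (3.4), take $\tau=\theta$, so that $I_2\lessapprox V^{-11/3}$. The set $\{b>C_0\}$ contributes at most
$$V^{10/7}\,\mathbb E|f_\theta|^{48/7}1_{\{b>C_0\}}\le V^{10/7}I_1^{4/7}I_2^{3/7}\lessapprox V^{-1/7}.\qquad∎$$

## 4. Proof of Theorem 3

Now $d=4$. The functions $G_{\sigma,K}$ are defined for each fixed $x_1$, and Proposition 8 remains true after integration in $x_1$. The letter $\theta$ denotes intervals of length $1/V$, so $f=V^{-1/2}\sum_\theta f_\theta$.

### Step 1. The weights

Choose a probability density $\Omega_\theta\asymp V^{-10}(1+|y|_\theta)^{-10}$ that is band-limited for $|\cdot|_\theta$. Choose a probability density $\phi\asymp(1+|t|)^{-20}$ on $\mathbb R$ with spectrum in $[-1,1]$. Both are obtained by convolving with a kernel $\eta_0$. Put
$$m_\theta=1+|f_\theta|^{8/7}*\Omega_\theta,\qquad m=\operatorname{av}_\theta m_\theta,\qquad\mathcal A_KF(x)=\int F(x-Kte_2)\phi(t)\,dt.$$
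The function $m_\theta$ is tempered and band-limited for $|\cdot|_\theta$. Also $|f_\theta|^{8/7}\ll m_\theta$ and $m\ll\mathcal A_Vm$.

For $V\le K\le V^2$ put $L=V^2/K$. For $|\sigma|=1/L$ let
$$m_\sigma=\operatorname{av}_{\theta\subset\sigma}m_\theta,\qquad m_{\sigma,K}=\mathcal A_Km_\sigma.$$
Condition (2.4) holds for $\sigma$ and $K$, because $KL^3\le V^4\ll H$.

Given $\theta\subset\sigma$, every $y\in\mathbb R^4$ can be written as
$$y=te_2+\tilde y,\qquad|t|/K+|\tilde y|_\theta\ll|y|_{\sigma,K}.\tag{4.1}$$
Indeed, choose $t$ so that $\tilde y\cdot\Gamma'(s_\theta)=0$. Then $t\ll K|y|_{\sigma,K}$, and the polynomial $\tilde y\cdot\Gamma'$ is $O(K|y|_{\sigma,K})$ on $\sigma$. By Markov's inequality it is $O(KLV^{-1}|y|_{\sigma,K})$ on $\theta$. Since $KL=V^2$, this proves (4.1). In particular $m_{\sigma,K}$ is tempered for $|\cdot|_{\sigma,K}$.

We next show that, for an absolute constant $C_1$,
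$$\mathbb E\,m_{\sigma,K}^71_{\{m_{\sigma,K}>C_1\}}\lessapprox(L/K)^3(1+KH^{-1/3}).\tag{4.2}$$
The operator $\mathcal A_K$ annihilates $f_\tau\overline{f_{\tau'}}$ when $\tau,\tau'$ have length $1/K$ and are neither equal nor adjacent. Hence
$$\mathcal A_K|f_\theta|^2\ll\operatorname{av}_{\tau\subset\theta}\mathcal A_K|f_\tau|^2\ll G_{\theta,K}.$$
By Jensen's inequality,
$$m_{\sigma,K}\ll1+(\widetilde G-C_0)_+^{4/7},\qquad\widetilde G=\operatorname{av}_{\theta\subset\sigma}G_{\theta,K}*\Omega_\theta.$$
The function $\widetilde G$ is a probability average, over vectors $(y_\theta)$, of the functions $\operatorname{av}_\theta G_{\theta,K}(x-y_\theta)$. Each of these is the function $G_{\sigma,K}$ for the coefficients $a_ne(-y_\theta\cdot\Gamma(s_n))$, $s_n\in\theta$. Now (4.2) follows from (3.3) and the convexity of $(t-C_0)_+^4$.

### Step 2. The average weight is rarely large

In this step, redefine $\mathcal P_{V^2}$ to be the multiplier $\chi(V^2\xi_2)$. For $V\le K_1\le V^2$ we then have
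$$\mathcal A_{K_1}m=\sum_{K_1\le K\le V^2}\mathcal P_K\mathcal A_{K_1}m.$$
Fix $K_1\le K$. With $|\sigma|=1/L=K/V^2$, the corresponding term is $\operatorname{av}_\sigma F_\sigma$, where $F_\sigma=\mathcal P_K\mathcal A_{K_1}m_\sigma$.

The kernel of $\mathcal P_K\mathcal A_{K_1}$ is bounded by a constant times that of $\mathcal A_K$, so $|F_\sigma|\ll m_{\sigma,K}$. Each frequency of $F_\sigma$ lies in the spectrum of some $m_\theta$ with $\theta\subset\sigma$, and has $|\xi_2|\le8/K$. By (4.1), $F_\sigma$ is band-limited for $|\cdot|_{\sigma,K}$.

Apply Lemma 4 with this norm, the weight $m_{\sigma,K}$ and $\lambda=C_1$. Then $F_\sigma^\flat=O(1)$, and $\mathbb E|F_\sigma^\sharp|^7$ obeys the bound (4.2). If $K<V^2$, we still have $|\xi_2|\ge1/K$ on the spectrum of $F_\sigma^\sharp$. If $K=V^2$, there is only one $\sigma$. In either case Corollary 6(a) shows that $\Phi_{K_1,K}=\operatorname{av}_\sigma F_\sigma^\sharp$ satisfies
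$$\mathbb E\frac{|\Phi_{K_1,K}|^{12}}{(\mathcal A_Km)^5}\lessapprox L^{-6}\Big(\frac LK\Big)^3(1+KH^{-1/3})=V^{-6}(1+KH^{-1/3})\ll\frac{K^2}{H^2}.$$
The last inequality uses $K\ge V\asymp H^{1/4}$.

Put
$$h_K=\sum_{V\le K_1\le K}|\Phi_{K_1,K}|^{12}(\mathcal A_Km)^{-5},\qquad\mathcal M=\max_{V\le K\le V^2}\mathcal A_Km.$$
The decomposition gives
$$\mathcal M\lessapprox1+\sum_{K_1\le K}|\Phi_{K_1,K}|\lessapprox1+\mathcal M^{5/12}\sum_Kh_K^{1/12}.$$
Since $m\ll\mathcal M$, we conclude that
$$m\lessapprox1+\sum_{V\le K\le V^2}h_K^{1/7},\qquad\mathbb Eh_K\lessapprox K^2/H^2.\tag{4.3}$$

### Step 3. The twentieth moment

Apply Lemma 4 to $f_\theta$, with the norm $|\cdot|_\theta$, the weight $m_\theta^{7/8}$ and $\lambda=V^{1/2}$. This gives
$$|f_\theta^\flat|\ll\min(|f_\theta|,V^{1/2}),\qquad|f_\theta^\sharp|\ll V^{-1/14}m_\theta.$$
Put $f^\flat=V^{-1/2}\sum_\theta f_\theta^\flat$ and $h_1=|f^\flat|^{20}m^{-9}$. By Corollary 6(b) and (3.4),
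$$\mathbb Eh_1\lessapprox\operatorname{av}\mathbb E|f_\theta^\flat|^{20}m_\theta^{-9}\ll\operatorname{av}\mathbb E|f_\theta^\flat|^{68/7}\lessapprox1.$$
Also $|f-f^\flat|\ll V^{3/7}m$, and $m\ge1$. Together with (4.3), this yields the pointwise bound
$$|f|\lessapprox\big(H^{3/28}+h_1^{1/20}\big)\Big(1+\sum_{V\le K\le V^2}h_K^{1/7}\Big).\tag{4.4}$$

### Step 4. Summing over the points

Let $K=1$ or $V\le K\le V^2$. Each term of $h_K$ is a power of the modulus of a function band-limited for the norm $|y|/K$, multiplied by a weight tempered for that norm. By (2.1), on a cube $Q$ of side $K$,
$$\sup_Qh_K\ll K^{-4}\int h_K(y)(1+|y-c_Q|/K)^{-100}\,dy.$$
Sum this over the cubes of a grid that meet the box (1.2). Our constructions commute with translations, so $h_K$ has period $H$ in $x_2$, as each $f_\theta$ does. Averaging over $H$ consecutive periods gives
$$\sum_Q\sup_Qh_K\ll K^{-4}H^6\,\mathbb Eh_K.$$
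If $Q$ contains $n_Q$ of the points, then $\sum n_Q^2\le B(K)$. By Cauchy–Schwarz,
$$\frac1Z\sum_jh_K(\mathbf x_j)^{1/2}\ll\Big(\frac{H^6B(K)}{K^4Z^2}\,\mathbb Eh_K\Big)^{1/2}.$$
With respect to the measure $Z^{-1}\sum_j\delta_{\mathbf x_j}$, this bounds the first factor of (4.4) in $L^{10}$ and the second in $L^{7/2}$. The measure has mass at most $1$, and $\frac1{10}+\frac27<1$. Hölder's inequality now gives Theorem 3. ∎

## 5. The Bombieri–Iwaniec method

In this section we prove Theorem 2 in the range
$$T^{0.39}\ll M\ll T^{1/2},\tag{5.1}$$
with arbitrary fixed implied constants. All decimals are exact. Put
$$W=T^{0.284},\qquad H=T^{0.074},\qquad N=M/W,\qquad R=N/H,\qquad J=T/M^2.$$
Then
$$T=W^3H^2,\qquad W=JR^2,\qquad J\gg1,\qquad R\gg T^{0.032},\qquad N\ll T^{0.216}.$$

Take $P$ large and $\delta$ small. Extend $F$ to $[\frac12,3]$ by continuing $F'(y)-y^{-\beta}$ with its Taylor polynomials at the endpoints. Let $g(y)=TF(y/M)$. Then $g'''>0$ and $g'''\asymp H^2/N^3$.

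Let $z(\alpha)$ be the inverse function of $g''/2$. Its domain is an interval $\mathcal D$ on which $|\alpha|\asymp J$. Define
$$\mu(\alpha)=g'''(z(\alpha))/6,\qquad\lambda(\alpha)=g'(z(\alpha))-2\alpha z(\alpha).$$
When $F'(y)=y^{-\beta}$, the function $z$ is a multiple of $|\alpha|^{-1/(\beta+1)}$. Hence, for small $\delta$,
$$\lambda'=-2z,\qquad|z^{(i)}|\asymp MJ^{-i}\quad(i=1,2,3),\qquad|(\log\mu)'|\asymp J^{-1}.\tag{5.2}$$

Choose a smooth $\psi$ supported in $[-1,1]$ with $\sum_j\psi(t-j)=1$. The sum in Theorem 2 is
$$S=\sum_{j:\,jN\in I}S_j+O(N),\qquad S_j=\sum_m\psi(m/N-j)e(g(m)).$$

### 5.1. Choice of fractions

The images of the intervals $[(j-4)N,(j-3)N)$ under $g''/2$ are disjoint and have length $\asymp R^{-2}$. In each half of the $j$th image take a fraction of least denominator. Let $\alpha_j=a_j/q_j$ be whichever of the two has the larger denominator. The two fractions are distinct and within $O(R^{-2})$ of each other, so $q_j\gg R$. Any interval of length $\ell$ contains $O(1+R^2\ell)$ of the $\alpha_j$.

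Suppose that $q_j\ge Q>1$. Then one of the halves contains no fraction with denominator less than $Q$. By Dirichlet's theorem, every point in the middle third of that half is within $1/(q_0Q)$ of a fraction with denominator $q_0<Q$. This fraction lies outside the half, so $q_0\ll R^2/Q$. The set of all such points of $\mathcal D$ has measure $O(JR^2/Q^2)$. Hence $Q\ll R^2$, and there are $O(WR^2/Q^2)$ such $j$.

The indices therefore fall into dyadic classes
$$\mathcal J_u=\{j:Ru\le q_j<2Ru\},\qquad1\ll u\ll R,\qquad|\mathcal J_u|\ll W/u^2.$$

### 5.2. Poisson summation

Fix $j\in\mathcal J_u$ and drop the index. The functions $z,\mu,\lambda$ are evaluated at $a/q$. Taylor's formula gives
$$g(m)=\text{constant}+\frac aqm^2+\lambda m+\mu(m-z)^3+r(m-z).$$
Since $TN^4/M^4\le1$, the function $\psi_j(t)=\psi(t+z/N-j)e(r(Nt))$ has bounded derivatives up to order $20$. It is supported in $[2,5]$.

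Let $\mathfrak g(l)=\sum_{m\bmod q}e((am^2+lm)/q)$, and let $\bar a\in[0,q)$ be the inverse of $a$ modulo $q$. We have $|\mathfrak g(l)|\le\sqrt{2q}$. The substitution $m\mapsto m-\bar an$ shows that
$$\mathfrak g(b+2n)=e\big(-(\bar an^2+\bar abn)/q\big)\mathfrak g(b).$$
Apply Poisson summation modulo $q$. Write the dual variable as $l=b+2n$ with $b\in\{\lfloor q\lambda\rfloor,\lfloor q\lambda\rfloor-1\}$, and put $\kappa=q\lambda-b\in[0,2)$. We obtain
$$|S_j|\ll\frac N{\sqrt q}\sum_b\left|\sum_ne\Big(-\frac{\bar an^2+(\bar ab+2z)n}q\Big)\int\psi_j(t)e\big(\Lambda(t^3-3\xi_nt)\big)\,dt\right|,$$
where
$$\Lambda=\mu N^3\asymp H^2,\qquad\xi_n=\frac{2n-\kappa}{3\mu qN^2},\qquad\mu qN^2\asymp Hu.$$
By stationary phase, and by integration by parts when $\xi_n\notin[1,36]$, the integral equals
$$\frac{e(1/8)\,\psi_j(\sqrt{\xi_n})}{(6\Lambda\sqrt{\xi_n})^{1/2}}\,e(-2\Lambda\xi_n^{3/2})+O\big(H^{-3}(1+|\xi_n|)^{-2}\big).$$
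The main term is taken to be zero unless $4\le\xi_n\le25$. The errors contribute $O(N^{1/2}(Hu)^{1/2}H^{-2})=O(N^{1/2})$ to $S_j$, because $Hu\ll N\ll H^4$.

In the main term $n\asymp Hu$, and
$$2\Lambda\xi_n^{3/2}=\nu(n-\kappa/2)^{3/2},\qquad\nu=2(2/3)^{3/2}(\mu q^3)^{-1/2}\asymp H^2(Hu)^{-3/2}.$$
This differs from $\nu n^{3/2}-\frac34\kappa\nu n^{1/2}$ by a function of $n/(Hu)$ with $C^2$ norm $O(u^{-2})=O(1)$. Absorb the difference into the amplitude. The amplitude is then $H^{-1}\Theta_j(n/(Hu))$, where the $\Theta_j$ have bounded $C^2$ norms and are supported in a fixed compact subset of $(0,\infty)$.

Cover the resulting range of $n$ by $O(1)$ disjoint blocks $[H_*,4H_*)$, where $H_*\asymp Hu$ is a power of four. Remove $\Theta_j$ by Fourier inversion, using the uniform bound $\widehat\Theta_j(t)\ll(1+|t|)^{-2}$. Since $N/(H\sqrt q)\asymp(N/H_*)^{1/2}$, we get
$$\sum_{j\in\mathcal J_u}|S_j|\ll N^{1/2}\Big(W+\sup\sum_{j\in\mathcal J_u}|f(\mathbf x_j)|\Big).\tag{5.3}$$
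Here $f$ is as in Theorem 3, with parameter $H_*$, and
$$\mathbf x_j=\Big(-\tfrac34\kappa\nu H_*^{1/2},\ \ H_*\Big\{\frac{\bar ab+2z}q\Big\},\ \ \nu H_*^{3/2},\ \ H_*^2\,\frac{\bar a}q\Big).$$
Braces denote the fractional part. The supremum is over $H_*$, the two choices of $b-\lfloor q\lambda\rfloor$, and coefficients $|a_n|\le1$ independent of $j$. The points lie in the box (1.2) for $H_*$.

### 5.3. Spacing

**Lemma 9.** Let $1\le K\ll N^{1/2}$ and $\Delta=K/H^2$. The points $(\mathbf x_j)_{j\in\mathcal J_u}$ satisfy
$$B(K)\lessapprox W+W^2\Delta^2+T^{0.53}\Delta^{12/7}.$$

*Proof.* Note that $\Delta\ll T^{-0.04}$ and $K\ll(HR)^{1/2}\ll R^2$. Use the subscripts $1,2$ for the data of a pair counted by $B(K)$. The fourth and third coordinates give
$$\Big|\frac{\bar a_1}{q_1}-\frac{\bar a_2}{q_2}\Big|\ll\frac\Delta{u^2},\qquad\frac{\mu_2q_2^3}{\mu_1q_1^3}=1+O(\Delta).\tag{5.4}$$
The second and first coordinates then give
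$$\operatorname{dist}\Big(\frac{\bar a_2b_2+2z_2}{q_2}-\frac{\bar a_1b_1+2z_1}{q_1},\mathbb Z\Big)\ll\frac K{Hu},\qquad|\kappa_2-\kappa_1|\ll\frac{Ku}H.\tag{5.5}$$
Write $a_i\bar a_i-q_i\bar q_i=1$, and associate with the pair the matrix
$$\begin{pmatrix}A&h\\C&D\end{pmatrix}=\begin{pmatrix}a_2&\bar q_2\\q_2&\bar a_2\end{pmatrix}\begin{pmatrix}a_1&\bar q_1\\q_1&\bar a_1\end{pmatrix}^{-1}\in SL_2(\mathbb Z).$$
Then $C=q_2\bar a_1-q_1\bar a_2\ll R^2\Delta$, and
$$\alpha_2=\frac{A\alpha_1+h}{C\alpha_1+D},\qquad C\alpha_1+D=\frac{q_2}{q_1},\qquad A-C\alpha_2=\frac{q_1}{q_2}.$$
The matrix and $\alpha_1$ determine the pair.

*The case $C\ne0$.* We have $A,D\ll|C|J$ and $AD\equiv1\pmod C$. So there are $O(|C|J^2)$ matrices for each $C$. Those with $|C|J$ below a large constant are $O(1)$ in number and contribute $O(W)$ pairs.

For any other matrix, consider
$$\Psi(\alpha)=\log\mu\Big(\frac{A\alpha+h}{C\alpha+D}\Big)-\log\mu(\alpha)+3\log(C\alpha+D)$$
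on the interval where $\frac12\le C\alpha+D\le2$ and both arguments of $\mu$ lie in $\mathcal D$. By (5.2),
$$\Psi'=\frac{3C}{C\alpha+D}+O(1/J),$$
so $|\Psi'|\asymp|C|$. By (5.4), $\Psi(\alpha_1)\ll\Delta$. There are thus $O(1+R^2\Delta/|C|)=O(R^2\Delta/|C|)$ choices of $\alpha_1$. Summing over the matrices gives $O(J^2R^4\Delta^2)=O(W^2\Delta^2)$ pairs.

*The case $C=0$.* Now $q_1=q_2=q$, $\bar a_1=\bar a_2$ and $\alpha_2=\alpha_1+h$. The value $h=0$ contributes $O(W)$ pairs. By (5.2) and (5.4), $h\ll J\Delta$. Fix $h\ne0$ and put
$$v=\frac{J\Delta}{|h|}\gg1,\qquad X=\frac{|h|M}J=\frac{M\Delta}v\ge1,\qquad\varphi(\alpha)=\lambda(\alpha+h)-\lambda(\alpha).$$
By (5.2), $|\varphi^{(i)}|\asymp XJ^{1-i}$ for $i=1,2,3$.

The first condition in (5.5) provides an integer $k$ with
$$k\equiv-\bar a_1(b_2-b_1)\pmod q,\qquad k=2(z_2-z_1)+O(KR/H).$$
The second gives $\varphi(\alpha_1)=(b_2-b_1)/q+O(K/N)$. Therefore
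$$\varphi'(\alpha_1)+k\ll KR/H,\qquad\operatorname{dist}(\varphi(\alpha_1)+k\alpha_1,\mathbb Z)\ll K/N.$$
The point $\alpha_1$ is at distance $\gg J$ from the ends of the domain of $\varphi$. So there is a unique $t_k$ with $\varphi'(t_k)=-k$, and
$$|\alpha_1-t_k|\ll\frac{KR}H\cdot\frac JX=\frac v{R^2}=o(J).$$
Each $k$ thus arises from $O(v)$ values of $\alpha_1$.

Put $\mathcal L(k)=\varphi(t_k)+kt_k$. Moving from $\alpha_1$ to $t_k$ changes $\varphi(\alpha)+k\alpha$ by $O((KR/H)v/R^2)$. Hence
$$\operatorname{dist}(\mathcal L(k),\mathbb Z)\ll\delta_1:=vK/N.\tag{5.6}$$
As a function of a real variable, $\mathcal L$ is defined on an interval of length $\asymp X$, and
$$|\mathcal L'''|=|\varphi'''/(\varphi'')^3|\asymp\lambda_3:=J/X^2.$$
The third derivative test [Ti, Theorem 5.11] gives, for $r\ge1$,
$$\sum_ke(r\mathcal L(k))\ll X(r\lambda_3)^{1/6}+X^{1/2}(r\lambda_3)^{-1/6}.$$
For $1\le U\le1/\delta_1$, the Fejér kernel bounds the number of solutions of (5.6) by
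$$\ll\frac XU+\frac1U\sum_{1\le r\le U}\Big|\sum_ke(r\mathcal L(k))\Big|.$$
With $U=\min(\delta_1^{-1},\lambda_3^{-1/7})$, this is
$$\ll XvK/N+X^{5/7}J^{1/7}+X^{5/6}J^{-1/6}.$$
The same bound is trivial if this value of $U$ is less than $1$.

Multiply by $v$ and sum over $h$. Since $\sum_hv\lessapprox J\Delta$ and $X\ll Xv=M\Delta$, the number of pairs is
$$\lessapprox JWK\Delta^2+(J^8M^5)^{1/7}\Delta^{12/7}+(JM)^{5/6}\Delta^{11/6}.$$
The first term is $O(W^2\Delta^2)$, because $K\ll R^2$. By (5.1), $J^8M^5=T^8M^{-11}\ll T^{3.71}$ and $JM\ll T^{0.61}$. So the other two terms are $O(T^{0.53}\Delta^{12/7})$. ∎

### 5.4. Conclusion in the range (5.1)

For $K=1$ we have $\Delta=T^{-0.148}$, and Lemma 9 gives
$$B(1)\lessapprox W+T^{0.272}+T^{0.277}\ll W.$$
Now let $H_*^{1/4}\le K\le4H_*^{1/2}$. Lemma 9 applies because $H_*\ll N$. Here $\Delta\gg H^{-7/4}=T^{-0.1295}$. Hence $W^2\Delta^2\gg T^{0.309}\ge W$ and $W^2\Delta^{2/7}\gg T^{0.531}$. It follows that
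$$B(K)\lessapprox W^2\Delta^2=W^2K^2/H^4.$$

Apply Theorem 3 with $H_*\asymp Hu$ and $Z\asymp W/u^2$. Since $H^{3/28}\le T^{0.008}$ and $H^6/W=T^{0.16}$,
$$\sum_{j\in\mathcal J_u}|f(\mathbf x_j)|\lessapprox\frac W{u^2}\cdot T^{0.008}u^{1/2}\cdot u^{8/7}\ll WT^{0.008}.$$
Insert this in (5.3) and sum over $u$. As $N\ll M^{1/2}$, we obtain
$$S\lessapprox N^{1/2}WT^{0.008}=M^{1/2}T^{0.142+0.008}=M^{1/2}T^{3/20}.$$

## 6. Proofs of Theorems 2 and 1

Write $S(T,M)$ for any sum of the type in Theorem 2. We use van der Corput's two processes [GK, Chapter 3].

**(A)** For $1\le D\le MT^{-0.3}$,
$$|S(T,M)|^2\ll\frac{M^2}D+\frac MD\sum_{1\le d\le D}|S(T_d,M)|,\qquad T_d\asymp Td/M.$$

**(B)** With $T^*\asymp T$ and $M^*\asymp T/M$,
$$S(T,M)\ll MT^{-1/2}\big(1+\max|S(T^*,M^*)|\big)+\log T.$$

Up to sign, the new phases again satisfy (1.1), with $\beta+1$ in (A) and $1/\beta$ in (B). The parameter $P$ decreases by $O(1)$ and $\delta$ becomes $O(\delta)$. We apply the processes a bounded number of times, so these changes are harmless.

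By (B), the bound of Theorem 2 for lengths $\asymp T/M$ implies the same bound for length $M$. Section 5 therefore proves the theorem for
$$T^{0.39}\ll M\ll T^{0.61},\tag{6.1}$$
and it remains only to treat $M\le T^{0.39}$.

If $M\le T^{11/30}$, the classical exponent pair $(\frac1{14},\frac{11}{14})$ gives
$$S(T,M)\ll T^{1/14}M^{5/7}\le M^{1/2}T^{3/20}.$$

If $T^{11/30}\le M\le T^{0.39}$, apply (A) with $D=MT^{-0.3}$. Then $M\ll T_d\ll T^{0.7}$. When $T_d\ge T^{2/3}$ we have $T_d^{1/2}\ll M\le T_d^{0.585}$. This lies in the range (6.1) for $T_d$, so
$$S(T_d,M)\lessapprox M^{1/2}T_d^{3/20}\ll T^{0.195+0.105}=T^{0.3}.$$
There are $O(DT^{-1/30})$ other values of $d$. For these, the second derivative test gives $S(T_d,M)\ll T_d^{1/2}\le T^{1/3}$. In total,
$$\sum_{d\le D}|S(T_d,M)|\lessapprox DT^{0.3}.$$
Hence $|S(T,M)|^2\lessapprox MT^{0.3}$. This proves Theorem 2. ∎

Finally, for $t\ge2\pi$ the approximate functional equation [Ti, Chapter 4] gives
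$$|\zeta(\tfrac12+it)|\le2\Big|\sum_{m\le\sqrt{t/2\pi}}m^{-1/2+it}\Big|+O(1).$$
Split the sum dyadically and use partial summation. Theorem 2, with $F=\log$ and $T=t/2\pi$, bounds each piece by $O(t^{3/20+\varepsilon})$. Negative $t$ follow by conjugation. This proves Theorem 1. ∎
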